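\documentclass[11pt,oneside]{amsart}
\usepackage[centering]{geometry}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator*{\Av}{Av}
\newcommand\bG{\mathbf{G}}
\newcommand\bA{\mathbb{A}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\SO{\mathrm{SO}}
\newcommand\SU{\mathrm{SU}}
\newcommand\cD{\mathscr{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
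\newcommand\cU{\mathcal{U}}
\newcommand\sR{\mathsf{R}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fk{\mathfrak{k}}
\newcommand\fc{\mathfrak{c}}
\newcommand\fm{\mathfrak{m}}
\newcommand\eps{\varepsilon}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}

\title[The optimal sup-norm bound for almost all eigenforms]{The optimal sup-norm bound for almost all non-spherical Hecke eigenforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the sup-norm bound with the optimal exponent zero for almost all vector-valued Hecke eigenforms on a large class of compact arithmetic locally symmetric spaces. This covers holomorphic forms on every Shimura curve over a totally real field other than $\QQ$. It also covers minimal $K$-types on hyperbolic manifolds of any dimension $n\geq 4$ attached to quadratic forms over a field of degree at least $27$. Apart from one borderline case, we show that the pointwise norm of the form converges uniformly to a constant. A version holds for all simple groups.
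\end{abstract}

\maketitle

\section{Introduction}
Upper bounds for automorphic forms usually save a small power over a local estimate, whereas a typical form is expected to show no power growth at all. In this paper we confirm this expectation for vector-valued forms on many compact quotients.

\subsection{The sup-norm problem}
Iwaniec and Sarnak \cite{IS} improved the local bound $\lambda^{1/4}$ for Hecke--Maa{\ss} forms on arithmetic surfaces to $\lambda^{5/24+\eps}$, and they conjectured $\lambda^\eps$ on compact sets. Power savings in higher rank are due to Blomer--Maga \cite{BM} and Marshall \cite{Ma}. For holomorphic forms of weight $k$ on Shimura curves over $\QQ$, Khayutin and Steiner \cite{KS} lowered the exponent from $1/2$ to $1/4$. Blomer, Harcos, Maga and Mili\'cevi\'c introduced the problem for vector-valued forms whose $K$-type has growing dimension. They obtained a power saving first for $\SL_2(\ZZ[i])$ \cite{BHMM1}, and recently for minimal $K$-types on $\GL_n(\ZZ)$ \cite{BHMM2}.

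All these exponents are far from zero. In general there are thin families with power growth \cite{RS,BrM}, so the exponent zero can be expected only for almost all forms. We are not aware of an earlier result of this strength on any compact locally symmetric space of non-compact type.

\subsection{Vector-valued forms and their archimedean data}
Let $F$ be a number field of degree $g$. Let $\bG$ be a connected, absolutely almost simple $F$-group, assumed adjoint if it is of type $A_1$. \emph{We assume throughout that $\bG$ is compact at some archimedean place and non-compact at another.} The identity component of $\bG(F\otimes\RR)$ is $G_\infty=G\times C$, where $G$ collects the non-compact places and $C$ the compact ones. Let $K\subseteq G$ be a maximal compact subgroup, fix a compact open subgroup $K_f\subseteq\bG(\bA_f)$, and put
\[
K_\infty:=K\times C,\qquad Y:=\bG(F)\backslash\bG(\bA)/K_f,\qquad X:=Y/K_\infty,\qquad d:=\dim X.
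\]
Thus $X$ is a finite union of compact congruence quotients of $G/K$. We give $X$ and $Y$ their natural probability measures.

Fix any orthogonal decomposition of $L^2(Y)$ into irreducible representations $\pi$ of $G_\infty$ on which the Hecke operators outside a fixed finite set of places act by scalars. Decompose each $\pi$ orthogonally into irreducible representations of $K_\infty$. We call these pieces \emph{eigenforms}. If $\Phi$ is an eigenform of type $\tau_\Phi$, with orthonormal basis $(\phi_i)$, then
\[
|\Phi(x)|^2:=\frac1{\dim\tau_\Phi}\sum_i|\phi_i(x)|^2
\]
is a function on $X$ of integral $1$. The norm used in \cite{BHMM1,BHMM2} is $(\dim\tau_\Phi)^{1/2}|\Phi|$. We study
\[
\cD(\Phi):=\bigl\||\Phi|^2-\mathbb{E}|\Phi|^2\bigr\|_\infty,
\]
where $\mathbb{E}$ is the orthogonal projection onto locally constant functions. If $X$ is connected, then $\mathbb{E}|\Phi|^2=1$. In any case
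\[
1\leq\sup_{x\in X}|\Phi(x)|^2\ll 1+\cD(\Phi).
\]

Write $\operatorname{Lie}(G_\infty)=\fp\oplus\fk\oplus\fc$, with the Euclidean structure given by the Killing form and the Cartan involution. Let $\Delta_\fp$, $\Delta_\fk$, $\Delta_\fc$ be minus the sums of squares of orthonormal bases of the three summands. Each acts on an eigenform $\Phi$ by a scalar. Their sum $\Delta$ is the Laplacian of $Y$, and we denote its eigenvalue by $t_\Phi^2$. Let $\cF(T)$ be the set of eigenforms with $t_\Phi\leq T$. Let $\cF_{\min}(T)$ consist of those among them whose type is minimal, in the sense of Vogan, in the ambient $\pi$. Averages and proportions count each eigenform with its number of components:
\[
\|\cF\|:=\sum_{\Phi\in\cF}\dim\tau_\Phi,\qquad
\Av_{\cF}\cD^2:=\frac1{\|\cF\|}\sum_{\Phi\in\cF}\dim\tau_\Phi\cdot\cD(\Phi)^2.
\]

\subsection{Optimal sup-norm bounds}
Without arithmetic one has $\cD(\Phi)\ll T^{d+\eps}$ on $\cF(T)$; see Lemma~\ref{lem:sobolev}. Our first theorem gives decay instead.

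\begin{theorem}\label{thm1}
Let $\bG$ and $\vartheta$ be as in one of the following cases:
\begin{enumerate}
\item[(a)] $\bG=\SO(V)$ for a quadratic space of dimension $N\geq5$, and $\vartheta=gN/9$;
\item[(b)] $\bG=\SU(V)$ for a Hermitian space of dimension $N\geq3$ over a quadratic extension $E/F$, and $\vartheta=gN/9$;
\item[(c)] $\bG=PB^\times$ for a quaternion algebra $B/F$, and $\vartheta=g$.
\end{enumerate}
Then
\[
\Av_{\cF(T)}\cD^2\ll T^{2d-\vartheta+\eps},\qquad
\Av_{\cF_{\min}(T)}\cD^2\ll T^{3d-1-\vartheta+\eps}.
\]
In particular, if $\vartheta\geq3d$, then in either family all but a proportion $O(T^{-1/2+\eps})$ of the forms satisfy $\cD(\Phi)\leq T^{-1/4}$, and hence $\sup|\Phi|\ll1$.
\end{theorem}

Suppose that there is just one non-compact place. Then $\vartheta\geq3d$ holds in the following cases.
\begin{center}
\begin{tabular}{lcl}
$G/K$ & case & condition\\ \hline
hyperbolic plane & (c) & $g\geq6$\\
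hyperbolic $3$-space & (c) & $g\geq9$\\
real hyperbolic $n$-space, $n\geq4$ & (a) & $g\geq27$\\
complex hyperbolic $n$-space, $n\geq2$ & (b) & $g\geq54$\\
$\SL_n(\RR)/\SO(n)$, $n\geq3$ & (b) & $g\geq14(n+1)$
\end{tabular}
\end{center}
For the hyperbolic spaces the condition is independent of the dimension.

For holomorphic forms on Shimura curves we can reach every degree $g\geq2$. Let $F$ be totally real, and let $B$ be split at exactly one real place $v_1$. Then $G=\mathrm{PSL}_2(\RR)$ and $C=\SO(3)^{g-1}$. A holomorphic eigenform of even weight $(k_1,\dots,k_g)$ is the minimal type in a representation $\pi$ that is a holomorphic discrete series of weight $k_1$ at $v_1$ and has dimension $k_i-1$ at $v_i$ for $i\geq2$. These are the Jacquet--Langlands transfers of Hilbert cusp forms of that weight. Let $\cH(T)$ be the set of such forms with all $k_i\in[T,2T]$. It has $\asymp T^{2g}$ elements.

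\begin{theorem}\label{thm2}
Let $g\geq2$ and $0<\eta<1$. All but $O_\eta(T^{2g-\eta})$ forms in $\cH(T)$ satisfy
\[
\cD(\Phi)\leq T^{1-g/2+\eta}.
\]
Thus almost all of them satisfy $\sup|\Phi|\ll T^\eps$. If $g\geq3$, then $\cD(\Phi)\to0$ along a subfamily of density one.
\end{theorem}

The third theorem treats arbitrary groups, and it does not average over the weights at the compact places. Let $\rho=\bigotimes_v\rho_v$ be an irreducible representation of $C$ with highest weights $\lambda_v$. With $\varrho$ the half-sum of the positive roots, put
\[
m(\rho):=\prod_v\min_{\alpha>0}\langle\lambda_v+\varrho,\alpha^\vee\rangle.
\]
Let $\cF(T,\rho)$ be the set of eigenforms on which $C$ acts through $\rho$ and $\Delta_\fp+\Delta_\fk\leq T^2$. Define $\cF_{\min}(T,\rho)$ as before.

\begin{theorem}\label{thm3}
For any $\bG$ as above, and uniformly in $\rho$ and sufficiently large $T$,
\[
\Av_{\cF(T,\rho)}\cD^2\ll T^{2d+\eps}m(\rho)^{-1/30},\qquad
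\Av_{\cF_{\min}(T,\rho)}\cD^2\ll T^{3d-1+\eps}m(\rho)^{-1/30}.
\]
\end{theorem}

This gives uniform convergence for almost all forms once $m(\rho)\geq T^{90d}$, and a single compact place is enough for that. For scalar components we obtain the order of magnitude of a random wave.

\begin{corollary}\label{cor}
In the situation of Theorem~\ref{thm1}, assume that $\vartheta>2d$. Then $L^2(Y)$ has an orthonormal basis of joint eigenfunctions of $\Delta$, the centre of the enveloping algebra and the Hecke operators in which a subsequence of density one satisfies $\|\phi\|_\infty\ll\sqrt{\log\lambda_\phi}$. Here $\lambda_\phi$ is the Laplace eigenvalue.
\end{corollary}

\begin{remark}
If $X$ is connected and $\cD(\Phi)\to0$, then $\Phi$ has no zeros. Moreover, the mass of $\Phi$ on any set of positive measure is asymptotic to the volume of that set, however small the set is.
\end{remark}

\begin{remark}
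Our results concern almost all forms, and they give no new bound for a prescribed one. In Theorem~\ref{thm1} exceptions are unavoidable, because the families contain the spherical forms with power growth found in \cite{RS,BrM}. The growing weights at the compact places are essential. We therefore say nothing about $\GL_n(\ZZ)$ or about the scalar conjecture of \cite{IS}.
\end{remark}

\subsection{Quantum variance and counting}
The function $|\Phi|^2$ is essentially a combination of $T^d$ Maa{\ss} forms $\psi_j$ on $X$. This number does not depend on the weights at the compact places, but the size of the family does. Hence a strong enough mean square bound for the coefficients $\langle|\Phi|^2,\psi_j\rangle$ controls $|\Phi|^2$ at all points simultaneously.

We bound this mean square by conjugating $\psi_j$ with Hecke operators and computing a Hilbert--Schmidt norm. This device goes back to Kurlberg--Rudnick \cite{KR} and Brooks--Le Masson--Lindenstrauss \cite{BLL}. Quantum variance on arithmetic surfaces was studied by Luo--Sarnak \cite{LS}, who deduced discrepancy bounds from it, and by Nelson \cite{Ne}. Hezari and Rivi\`ere \cite{HR} used equidistribution at small scales to gain logarithms in $L^p$ bounds.

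On the geometric side we have to count rational elements near the identity, instead of near $K$. For classical groups we sort them by the image of $\gamma-1$, and we show that this subspace has small height. This admits Hecke operators of norm $T^{gN/9}$. The exponent grows linearly with the rank, which explains why the degree conditions above do not depend on $n$. For Theorem~\ref{thm2} we also count pairs of quaternions of equal norm. A different count of such pairs appears in \cite{KS}.

\subsection{Plan of the paper and notations}
Section~\ref{sec:arch} contains the archimedean preparations, and Section~\ref{sec:var} proves a general variance inequality. Section~\ref{sec:count} solves the counting problems and completes the proofs.

The parameter $T$ is sufficiently large, and $\eps>0$ is arbitrarily small and may change between lines. Implied constants may depend on $\bG$, $K_f$ and $\eps$. The right regular representation is denoted by $\sR$, and $f^*(x):=\overline{f(x^{-1})}$. Haar measures give mass one to $C$, $K_f$ and $\bG(F)\backslash\bG(\bA)$. The letters $p,p'$ denote prime ideals of $F$, and $q_p$ is the norm of $p$.

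\section{Archimedean preparations}\label{sec:arch}

\subsection{The spectral expansion of the pointwise norm}
Let $(\psi_j)$ be an orthonormal basis of $L^2(X)$ consisting of Hecke eigenfunctions with $\Delta_\fp\psi_j=r_j^2\psi_j$ and $r_j\geq0$. We use the standard local Weyl bound
\begin{equation}\label{weyl}
\sum_{r_j\leq r}|\psi_j(x)|^2\ll r^d,\qquad r\geq1,\quad x\in X.
\end{equation}
For $Q\geq1$, we say that $\Phi$ has \emph{scale at most $Q$} if $\Delta_\fp\leq Q^2$ and $\Delta_\fk\leq Q^4$ on $\Phi$.

The forms in $\cF(T)$ and $\cF(T,\rho)$ have scale at most $T$. A holomorphic form is killed by the lowering operator, so $\Delta_\fp$ acts on it by $O(k_1)$. Hence the forms in $\cH(T)$ have scale $O(T^{1/2})$.

\begin{lemma}\label{lem:sobolev}
Let $\Phi$ have scale at most $Q$. Let $Z\geq Q$ and $Q_1:=QZ^\eps$. Then
\[
\cD(\Phi)\ll Q_1^d\qquad\text{and}\qquad
\cD(\Phi)^2\ll Q_1^d\sum_{0<r_j\leq Q_1}\bigl|\langle|\Phi|^2,\psi_j\rangle\bigr|^2+Z^{-2}.
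\]
\end{lemma}

\begin{proof}
Let $\phi\in\Phi$ be a unit vector, and let $A_1,\dots,A_m\in\fp$ be unit vectors. We claim that
\begin{equation}\label{deriv}
\|A_1\cdots A_m\phi\|_2\ll_m Q^m.
\end{equation}
The highest weights of the $K$-types occurring in $\phi':=A_2\cdots A_m\phi$ differ from that of $\Phi$ by $O_m(1)$. Therefore their $\Delta_\fk$-eigenvalues differ from that of $\Phi$ by $O_m(Q^2)$. The Casimir operator $\Delta_\fp-\Delta_\fk$ is a scalar on $\pi$, so $\Delta_\fp\ll_mQ^2$ on these $K$-types. It follows that
\[
\|A_1\phi'\|_2^2\leq\langle\Delta_\fp\phi',\phi'\rangle\ll_m Q^2\|\phi'\|_2^2,
\]
and \eqref{deriv} holds by induction.

By the Leibniz rule and the Cauchy--Schwarz inequality, $\|\Delta_\fp^m|\Phi|^2\|_1\ll_mQ^{2m}$. Hence
\[
\langle|\Phi|^2,\psi_j\rangle\ll_m(Q/r_j)^{2m}\|\psi_j\|_\infty.
\]
Taking $m$ large and using \eqref{weyl}, we obtain
\[
|\Phi|^2-\mathbb{E}|\Phi|^2=\sum_{0<r_j\leq Q_1}\langle|\Phi|^2,\psi_j\rangle\psi_j+O(Z^{-1}).
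\]
The second bound follows from \eqref{weyl} by Cauchy--Schwarz. For the first, note that $|\Phi|^2$ has mass one, and that the kernel $\sum_{0<r_j\leq Q_1}\psi_j(x)\overline{\psi_j(y)}$ is $O(Q_1^d)$.
\end{proof}

\subsection{Test functions}
Let $\Pi_\cF$ be the orthogonal projection onto the span of a family $\cF$. A \emph{majorant} for $\cF$ is a function $h=f*f^*$, with $f$ bounded and compactly supported on $G_\infty$, such that $\Pi_\cF\leq4\sR(h)$. Such an $h$ is continuous, and $|h|\leq h(1)$.

Let $\cU$ be a bounded neighbourhood of $1$ in $G_\infty$ that is invariant under conjugation by $K_\infty$, and let $f$ be its indicator function scaled to mass one. Then $\sR(f)$ and its adjoint preserve each $K_\infty$-isotypic component of each $\pi$. Suppose that the span of $\cF$ is a sum of such components, and that $\|\sR(u)\phi-\phi\|_2\leq\frac12\|\phi\|_2$ for all $u\in\cU$ and all $\phi$ in this span. Then $\|\sR(f)^*\phi\|_2\geq\frac12\|\phi\|_2$ there. So $f*f^*$ is a majorant, with $h(1)=1/\operatorname{vol}(\cU)$.

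We have $\|\sR(\exp A)\phi-\phi\|_2\leq\|A\phi\|_2$. With a small constant $c>0$, we therefore get the following majorants.
\begin{itemize}
\item For $\cF(T)$, let $\cU$ be the ball of radius $c/T$. Then $h(1)\asymp T^{\dim G_\infty}$.
\item For $\cH(T)$, let
\begin{equation}\label{Uhol}
\cU=\{\exp A\exp A':\ A\in\fp,\ |A|\leq cT^{-1/2},\ A'\in\fk\oplus\fc,\ |A'|\leq c/T\}.
\end{equation}
Then $h(1)\asymp T^{3g-1}$.
\item For $\cF(T,\rho)$, construct $h_0$ on $G$ from the ball of radius $c/T$, and put $h=h_0\otimes(\dim\rho)\overline{\tr\rho}$. Then $h(1)\asymp T^{\dim G}(\dim\rho)^2$.
\end{itemize}

\subsection{The size of the families}

\begin{lemma}\label{lem:size}
Each of these three families satisfies $\|\cF\|\gg h(1)$. The subfamilies $\cF_{\min}(T)$ and $\cF_{\min}(T,\rho)$ satisfy $\|\cF\|\gg T^{1-d}h(1)$.
\end{lemma}

\begin{proof}
For $\cF(T)$ this is Weyl's law on $Y$. For $\cH(T)$, the Riemann--Roch theorem provides $\asymp T^g$ eigenforms of each weight, and each has dimension $\asymp T^{g-1}$. For $\cF(T,\rho)$, fix a small ball $U\subseteq G$ such that $U\times C$ embeds into $Y$. The $\rho$-isotypic part of $L^2(Y)$ contains $(\dim\rho)^2$ copies of $L^2(U)$. The bound follows from the min-max principle and Weyl's law for the Dirichlet problem on $U$.

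Now suppose that $\pi=\pi_G\otimes\rho$ contributes to $\cF(T/2)$, or to $\cF(T/2,\rho)$. Passing from any $K$-type to a minimal one increases the length of the highest weight by at most $O(1)$. Hence $\pi$ contributes a form of some type $\sigma\otimes\rho$ to $\cF_{\min}(T)$, or to $\cF_{\min}(T,\rho)$. It suffices to show that the part of $\pi_G$ on which $\Delta_\fk\leq T^2$ has dimension $O(T^{d-1}\dim\sigma)$.

Let $M_0$ be the centralizer in $K$ of a maximal abelian subspace of $\fp$, so that $\dim K/M_0\leq d-1$. By the subrepresentation theorem \cite[Th.~8.21]{CM}, $\pi_G|_K$ embeds into $\operatorname{Ind}_{M_0}^K\xi$ for some irreducible $\xi$. Frobenius reciprocity gives $\dim\xi\leq\dim\sigma$. On the induced representation, $\Delta_\fk$ dominates the connection Laplacian of a Hermitian bundle of rank $\dim\xi$ over $K/M_0$. The heat trace of this Laplacian is at most $\dim\xi$ times the scalar heat trace \cite{HSU}. Evaluating at time $T^{-2}$ gives the required bound.
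\end{proof}

\section{The variance inequality}\label{sec:var}

\subsection{Hecke operators}
Every point of $Y$ has a representative $y=(y_\infty,y_f)$ with $y_\infty$ in a fixed compact set and $y_f$ in a fixed finite set. From now on $y$ denotes such a representative. Fix a finite set $S$ of finite places, large enough that $K_f=K_S\prod_{p\notin S}K_p$, where $K_p$ is hyperspecial and contains the $p$-components of all the $y_f$. We may enlarge $S$ when convenient.

For large $L$, let $\cP$ be the set of $p\notin S$ with $L\leq q_p\leq2L$ at which $\bG$ splits. By Chebotarev's theorem, $|\cP|\gg L/\log L$.

We choose a dominant cocharacter $\mu$ as follows. It is the first coordinate cocharacter $e_1$ in case (a) of Theorem~\ref{thm1}, the fundamental coweight in case (c), and the coroot of the highest root otherwise. In all cases $\mu$ is conjugate to $-\mu$, and $\langle\varrho,\mu\rangle\leq h^\vee-1$, where $h^\vee$ is the dual Coxeter number.

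Let $t_p$ be the indicator function of $K_f\mu(\varpi_p)K_f$, scaled to have $L^2$-norm one, where $\varpi_p$ is a uniformizer. Then $T_p:=\sR(t_p)$ is self-adjoint. For a bounded dominant cocharacter $\nu$, the double coset of $\nu(\varpi_p)$ has volume $\asymp q_p^{2\langle\varrho,\nu\rangle}$. Moreover, the Satake transform of $t_p$ has bounded coefficients, so convolution by $t_p$ has norm $O(1)$ on $L^2(\bG(\bA_f))$. Both facts follow from Macdonald's formulae \cite{Mac}. Consequently, for $m\leq4$, the function $t_p^{*m}$ is supported on the double cosets with $\nu\leq m\mu$, and
\begin{equation}\label{heckebound}
\|t_p^{*m}\|_2\ll1,\qquad t_p^{*m}(\nu(\varpi_p))\ll q_p^{-\langle\varrho,\nu\rangle}.
\end{equation}

Let $\omega_j(p)\in[-1,1]$ be the eigenvalue on $\psi_j$ of the average over $K_f\mu(\varpi_p)K_f$.

\begin{lemma}\label{lem:gap}
If $r_j>0$, then $\sum_{p\in\cP}|\omega_j(p)|\ll L^{1/2+\eps}(1+r_j)^\eps$.
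\end{lemma}

\begin{proof}
Let $\bG(F_p)^+$ be the subgroup generated by unipotent elements. By strong approximation for the simply connected cover, the $\bG(F_p)^+$-invariant vectors in $L^2(\bG(F)\backslash\bG(\bA))$ are $G_\infty$-invariant. So they are orthogonal to $\psi_j$.

If $\bG$ has absolute rank at least two, we apply Oh's theorem \cite[Th.~1.1]{Oh}. In a unitary representation without such invariant vectors, it bounds the spherical matrix coefficient at $a$ by the Harish-Chandra function of $\mathrm{PGL}_2$ at $\operatorname{diag}(\alpha(a),1)$, where $\alpha$ is the highest root. This gives $\omega_j(p)\ll q_p^{-1/2}$.

In case (c), we have $|\omega_j(p)|\leq q_p^{-1/2}|\lambda_j(p)|$. Here $\lambda_j(p)$ is the normalized Hecke eigenvalue of the Jacquet--Langlands transfer of $\psi_j$, a cuspidal representation of conductor $\ll(1+r_j)^{O(1)}$. The claim follows from the Rankin--Selberg estimate $\sum_{q_p\leq2L}|\lambda_j(p)|^2\ll L^{1+\eps}(1+r_j)^\eps$; see \cite{Br}.
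\end{proof}

\subsection{The geometric side}
Put
\[
a_{pp'}:=t_p*t_{p'},\qquad b:=\frac1{|\cP|}\sum_{p\in\cP}t_p*t_p.
\]
These functions are nonnegative and invariant under inversion, and $b=1$ on $K_f$. For $\gamma\in\bG(F)$ write $\gamma^y:=y^{-1}\gamma y$. When we evaluate a function on $G_\infty$ or on $\bG(\bA_f)$ at $\gamma^y$, we mean the relevant component, and we extend $h$ by zero outside $G_\infty$. Define
\begin{equation}\label{defE}
\cE:=\sup_y\frac1{|\cP|^2}\sum_{p,p'\in\cP}\ \sideset{}{'}\sum_{\gamma}\ \sum_{u\in\bG(\bA_f)/K_f}|h(\gamma^y)|\,a_{pp'}(u)\,a_{pp'}(u^{-1}\gamma^y),
\end{equation}
where the dash restricts the sum to non-central $\gamma\in\bG(F)$. Equivalently,
\begin{equation}\label{defE2}
\cE=\sup_y\sideset{}{'}\sum_\gamma|h(\gamma^y)|\,(b*b)(\gamma^y).
\end{equation}
Let $\cE_Q\leq\cE$ be defined as in \eqref{defE}, with the extra condition that $\dist(yu,y)\leq1/Q$ in $X$.

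Let $s_\Phi\geq0$ be the eigenvalue of $\sR(b)$ on $\Phi$. We call $\Phi$ \emph{good} if $s_\Phi\geq1/2$, and \emph{bad} otherwise.

\begin{proposition}\label{prop}
Let $h$ be a majorant for a family $\cF$ of eigenforms of scale at most $Q$. Then
\begin{align}
\label{bad}\sum_{\Phi\in\cF\text{ bad}}\dim\tau_\Phi&\ll h(1)L^{-1+\eps}+\cE,\\
\label{good}\sum_{\Phi\in\cF\text{ good}}\dim\tau_\Phi\cdot\cD(\Phi)^2&\ll(QL)^\eps\left(\frac{Q^{2d}h(1)}L+Q^d\cE+Q^{2d}\cE_Q\right),\\
\label{all}\sum_{\Phi\in\cF}\dim\tau_\Phi\cdot\cD(\Phi)^2&\ll(QL)^\eps Q^{2d}\left(\frac{h(1)}L+\cE\right).
\end{align}
\end{proposition}

\begin{proof}
Put $b_0:=b-\mathbf{1}_{K_f}$, so that $0\leq b_0\leq b$. The contributions of different primes to $b_0$ have disjoint supports. Hence $\|b_0\|_2^2\ll1/|\cP|$ by \eqref{heckebound}. Since $\Pi_\cF\leq4\sR(h)$, we have
\[
\sum_{\Phi\in\cF}\dim\tau_\Phi\,(s_\Phi-1)^2\leq4\tr\bigl(\sR(b_0)\sR(h)\sR(b_0)\bigr)
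=4\int_Y\sum_\gamma h(\gamma^y)(b_0*b_0)(\gamma^y)\,dy.
\]
The finitely many central $\gamma$ contribute $O(h(1)/|\cP|)$, and the others contribute $O(\cE)$. This proves \eqref{bad}. As $b*b\geq\mathbf{1}_{K_f}$, the same computation gives
\begin{equation}\label{total}
\|\cF\|\leq4\tr\sR(h)\ll h(1)+\cE.
\end{equation}

For $r_j>0$, regard $\psi_j$ as a multiplication operator on $L^2(Y)$, and put
\[
B_j:=\frac1{|\cP|}\sum_{p\in\cP}T_p\psi_jT_p.
\]
For $\phi\in\Phi$ we have $\langle B_j\phi,\phi\rangle=s_\Phi\langle\psi_j\phi,\phi\rangle$. We sum this over an orthonormal basis of $\Phi$ and apply Cauchy--Schwarz. This yields
\begin{equation}\label{HS}
\sum_{\Phi\in\cF\text{ good}}\dim\tau_\Phi\,\bigl|\langle|\Phi|^2,\psi_j\rangle\bigr|^2\leq4\tr(B_j\Pi_\cF B_j^*)\leq16\tr(B_j\sR(h)B_j^*).
\end{equation}
The Hecke operators commute with each other and with $\sR(h)$. So the last trace is the average over $p,p'\in\cP$ of
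\begin{multline}\label{trace}
\tr\bigl(\overline{\psi_j}\,\sR(a_{pp'})\,\psi_j\,\sR(a_{pp'})\sR(h)\bigr)\\
=\int_Y\sum_\gamma\sum_u h(\gamma^y)\,a_{pp'}(u)\,a_{pp'}(u^{-1}\gamma^y)\,\psi_j(yu)\overline{\psi_j(y)}\,dy.
\end{multline}

A central $\gamma$ contributes to \eqref{trace} only if it lies in $K_f$. Its contribution is then $h(\gamma)\omega_j(p)\omega_j(p')$ if $p\neq p'$. If $p=p'$, it is at most $h(1)\|a_{pp}\|_2^2\ll h(1)$ in absolute value. By Lemma~\ref{lem:gap}, the central terms therefore contribute
\begin{equation}\label{central}
O\bigl(h(1)L^{-1+\eps}(1+r_j)^\eps\bigr)
\end{equation}
to the right-hand side of \eqref{HS}.

Put $Z:=QL$ and $Q_1:=QZ^\eps$. Fix an even Schwartz function $w\geq0$ with $w\geq1$ on $[-1,1]$, of the form $w(r)=\int_{-1}^1\widehat w(s)\cos(rs)\,ds$. We multiply \eqref{HS} by $w(r_j/Q_1)$ and sum over $r_j>0$. In the non-central terms of \eqref{trace}, this produces the kernel
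\[
\sum_{r_j>0}w(r_j/Q_1)\psi_j(yu)\overline{\psi_j(y)}\ll1+Q_1^d\,\mathbf{1}_{\dist(yu,y)\leq1/Q}.
\]
Indeed, the complete sum over $j$ is $O(Q_1^d)$ by \eqref{weyl}. It vanishes at distances beyond $1/Q_1$ by finite propagation speed, and the omitted terms with $r_j=0$ are $O(1)$. Together with \eqref{central}, we obtain
\[
\sum_{\Phi\in\cF\text{ good}}\dim\tau_\Phi\sum_{0<r_j\leq Q_1}\bigl|\langle|\Phi|^2,\psi_j\rangle\bigr|^2
\ll Z^\eps\left(\frac{Q^dh(1)}L+\cE+Q^d\cE_Q\right).
\]
Now \eqref{good} follows from Lemma~\ref{lem:sobolev} and \eqref{total}. Finally, \eqref{all} follows from \eqref{bad}, \eqref{good} and the bound $\cD(\Phi)\ll Q_1^d$.
\end{proof}

\section{Counting}\label{sec:count}
We use multiplicative heights relative to the number field at hand. The height $H(W)$ of a subspace is the projective height of its Pl\"ucker vector. A different choice of lattice or of archimedean norms changes heights by bounded factors. We need three results of Schmidt \cite{Sch} on subspaces of a fixed $N$-dimensional space:
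\begin{itemize}
\item there are $O(H^N)$ subspaces of height at most $H$;
\item $H(W^\perp)\asymp H(W)$ for a fixed non-degenerate form;
\item the points of a fixed lattice that lie in $W$ have covolume $\asymp H(W)$ in $W\otimes_\QQ\RR$.
\end{itemize}

\subsection{Orthogonal and unitary groups}

\begin{lemma}\label{lem:classical}
In cases \textup{(a)} and \textup{(b)}, let $h$ be the majorant for $\cF(T)$, and let $L=T^{gN/9}$. Then $\cE\ll h(1)/L$.
\end{lemma}

\begin{proof}
Put $E=F$ in case (a), and let $e:=[E:F]$. The group $y_fK_fy_f^{-1}$ stabilizes an $\cO_E$-lattice $\Lambda\subseteq V$, taken from a fixed finite set. After enlarging $S$, every $p\notin S$ is odd, $\Lambda_p$ is self-dual, and $K_p$ is its stabilizer.

Fix $y$ and $p,p'\in\cP$. It suffices to prove that
\begin{equation}\label{goal}
\sum_{\substack{\gamma\neq1\\ \|\gamma-1\|\ll1/T}}(t_p^{*2}*t_{p'}^{*2})(\gamma^y)\ll\frac1L,
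\end{equation}
where $\|\cdot\|$ is the operator norm on $V\otimes_\QQ\RR$. To each contributing $\gamma$ we attach
\[
W:=(\gamma-1)V,\qquad \Lambda':=\Lambda+\gamma\Lambda,\qquad A:=\Lambda'/\Lambda,\qquad M:=|A|.
\]
The space $V$ is anisotropic, so $V=W\oplus W^\perp$ with $W^\perp=\ker(\gamma-1)$. As $\det\gamma=1$, the dimension $j:=\dim_EW$ is at least $2$. We fix $j$ and the Cartan double cosets of $\gamma$ at $p$ and $p'$. There are $O(1)$ choices for these. They determine $M$, and $M\ll L^{4e}$.

\emph{Step 1: the number of subspaces $W$.} Let $\mathbf{w}$ span $\bigwedge^jW$. The map $\bigwedge^j(\gamma-1)$ is a nonzero multiple of $\mathbf{v}\mapsto\langle\mathbf{v},\mathbf{w}\rangle\mathbf{w}$. Hence the projective height of its matrix is $\asymp H(W)^2$. Its archimedean norms have product $O(T^{-jeg})$. Its finite norms, taken with respect to $\bigwedge^j\Lambda$, have product at most $M$, because $(\gamma-1)\Lambda\subseteq\Lambda'$. Therefore $H(W)^2\ll MT^{-jeg}$, and the number of possible $W$ is
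\begin{equation}\label{countW}
\ll M^{N/2}T^{-jegN/2}.
\end{equation}

\emph{Step 2: the contribution of a given $W$.} We claim that it is
\begin{equation}\label{givenW}
\ll M^{j-N/2}.
\end{equation}
The stabilizer of $\Lambda$ in $\bG(F)$ is discrete in $\bG(F\otimes\RR)$, so $\gamma$ is determined by $\gamma\Lambda$. This lattice differs from $\Lambda$ only at $p$ and $p'$. We may thus argue locally at one of these primes, say of norm $q$.

We first choose $A$. It is a submodule of $(W+\Lambda)/\Lambda\cong W/(W\cap\Lambda)$. At a prime of $E$ of norm $q$, the number of submodules with elementary divisor exponents $\alpha_1\geq\alpha_2\geq\cdots$ is the degree of a Hecke operator for $\GL_j$, if it is not zero. It is
\[
\ll q^{\sum_i(j+1-2i)\alpha_i}.
\]

Next, $A$ determines $\Lambda'$ and its dual $\Lambda''=\Lambda\cap\gamma\Lambda$. In the finite module $\Lambda'/\Lambda''$, with its induced form, $\Lambda/\Lambda''$ is totally isotropic and dual to $A$. The submodule $\gamma\Lambda/\Lambda''$ is a totally isotropic complement to it. Two such complements differ by a map from $A$ to its dual, and isotropy makes this map an alternating form in case (a) and a skew-Hermitian form in case (b).

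In case (a), let $A$ have exponents $(\alpha_i)$. These are the absolute values of the coordinates of the Cartan parameter $\nu$. There are $q^{\sum(i-1)\alpha_i}$ alternating forms on $A$. By \eqref{heckebound}, the weight in \eqref{goal} is $\ll q^{-\sum(N/2-i)\alpha_i}$. The coefficient of $\alpha_i$ in the total exponent is
\[
(j+1-2i)+(i-1)-(N/2-i)=j-N/2.
\]
This proves \eqref{givenW} in case (a).

In case (b), the prime splits in $E$. The two parts of $A$ have exponents $(\alpha_i)$ and $(\beta_i)$, given by the positive and the negative coordinates of $\nu$. The skew-Hermitian forms correspond to the pairings between the two parts, so there are $q^{\sum_{i,l}\min(\alpha_i,\beta_l)}$ of them. The weight is $\ll q^{-\sum((N+1)/2-i)(\alpha_i+\beta_i)}$. Let $\alpha'$ and $\beta'$ be the conjugate partitions. Then
\[
\sum_{i,l}\min(\alpha_i,\beta_l)=\sum_i\alpha_i'\beta_i',\qquad \sum_i(2i-1)\alpha_i=\sum_i(\alpha_i')^2,
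\]
and likewise for $\beta$. Hence the total exponent equals
\[
(j-N/2)\sum_i(\alpha_i+\beta_i)-\frac12\sum_i(\alpha'_i-\beta'_i)^2.
\]
This proves \eqref{givenW} in case (b).

Multiplying \eqref{countW} by \eqref{givenW}, we get
\[
(MT^{-egN/2})^j\ll(L^4\cdot L^{-9/2})^{ej}\leq L^{-1}.
\]
This proves \eqref{goal}.
\end{proof}

\subsection{Quaternion algebras}
Let $\bG=PB^\times$. Because of the compact place, $B$ is a division algebra. We may apply Proposition~\ref{prop} to the pullbacks of our eigenforms to a finite congruence cover of $Y$, since this does not change $\cD(\Phi)$. We use this freedom to simplify the reduced norms.

Only finitely many classes in $F^\times/F^{\times2}$ have even valuation at every finite place. Enlarge $S$ so that each nontrivial one is a non-square at some place of $S$. Then shrink $K_S$ so that it lies in the image of the norm one units of a maximal order. After this, every $\gamma$ with $(b*b)(\gamma^y)\neq0$ has square reduced norm.

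Let $\cO$ be the maximal order corresponding to $y_f$; it lies in a fixed finite set. Every $\gamma\in\bG(F)$ has a representative $\tilde\gamma\in\cO$ whose content $\mathfrak{a}$ belongs to a fixed set of ideal class representatives. We write $\nr(\tilde\gamma)\cO_F=\mathfrak{a}^2\mathfrak{n}$, and we call $\mathfrak{n}$ the \emph{type} of $\gamma$. After multiplying by a unit, all conjugates of $\nr(\tilde\gamma)$ have size $\asymp(\mathrm{N}\mathfrak{n})^{1/g}$. We call such a representative \emph{balanced}.

\begin{lemma}\label{lem:quat}
Let $L=T^g$. For the majorant of $\cF(T)$ we have $\cE\ll h(1)T^{-g+\eps}$. For the majorant of $\cH(T)$ we have $\cE\ll h(1)T^{1-g+\eps}$.
\end{lemma}

\begin{proof}
An element $\gamma$ contributing to \eqref{defE2} has type $\fm^2$, where $\fm\mid pp'$ for some $p,p'\in\cP$. Thus $\mathrm{N}\fm\asymp M$ with $M\in\{1,L,L^2\}$. The proportion of pairs with $\fm\mid pp'$ is $O(L^\eps/M)$. By \eqref{heckebound}, it follows that $(b*b)(\gamma^y)\ll L^\eps M^{-2}$.

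Write a balanced representative as $\tilde\gamma=\alpha+\beta$, with $\alpha\in\frac12\cO_F$ and $\beta\neq0$ of trace zero. Its norm is $m^2$ for some $m\in\cO_F$, so
\[
(m-\alpha)(m+\alpha)=\nr(\beta)\neq0.
\]
All conjugates of these numbers are bounded by a power of $T$. By the divisor bound, $\beta$ therefore determines $\gamma$ up to $O(T^\eps)$ choices.

The element $\beta$ lies in a fixed lattice commensurable with $\cO_F^3$. Suppose that it is bounded by $r_\iota$ under each embedding $\iota:F\to\CC$. Then the number of possible $\beta\neq0$ is $O(\prod_\iota r_\iota^3)$. Indeed, multiplication by a unit makes all the radii comparable, and there is no such $\beta$ unless $\prod r_\iota\gg1$.

For $\cF(T)$ we have $\prod r_\iota\ll MT^{-g}$. The contribution to $\cE/h(1)$ is then $\ll MT^{-3g+\eps}\leq T^{-g+\eps}$.

For $\cH(T)$ we have $\prod r_\iota\ll MT^{1/2-g}$. The contribution is then $\ll MT^{3/2-3g+\eps}$, which suffices if $M\leq L$. If $M=L^2$, then by \eqref{Uhol} the element $\beta$ lies in a box with sides $O(T)$, $O(T^{3/2})$, $O(T^{3/2})$ at $v_1$, and with sides $O(T)$ at the other places. This box contains $O(T^{3g+1})$ lattice points, and they contribute $O(T^{1-g+\eps})$.
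\end{proof}

\begin{lemma}\label{lem:pairs}
For the majorant of $\cH(T)$, with $L=T^g$ and $Q\asymp T^{1/2}$, we have $\cE_Q\ll h(1)T^{-g+\eps}$.
\end{lemma}

\begin{proof}
If $\dist(yu,y)\leq1/Q$, then there is $\gamma_1\in\bG(F)$ such that $\gamma_1^y$ has finite part in $uK_f$ and archimedean part within $O(1/Q)$ of $K_\infty$. Put $\gamma_2:=\gamma^{-1}\gamma_1$. The pair $(\gamma_1,\gamma_2)$ determines $(\gamma,u)$, and the Hecke weight in \eqref{defE} equals $a_{pp'}(\gamma_1^y)a_{pp'}(\gamma_2^y)$.

If $\gamma_1$ or $\gamma_2$ has trivial type, then $p=p'$, and the weight is $a_{pp}(\gamma^y)$. Since $b\leq b*b$, these terms contribute at most $2\cE/|\cP|$. This is acceptable by Lemma~\ref{lem:quat}. In all other terms both elements have type $pp'$, and the weight is $O(L^{-2})$. It remains to show that the number of such pairs, for all $p,p'$ together, is
\begin{equation}\label{pairgoal}
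\ll T^{3g}\log T.
\end{equation}

Take a balanced representative $\tilde\gamma_1$, whose norm is $\asymp T^2$ at every real place. Lift $\gamma$ to an element $\tilde\gamma$ of norm one that is close to $+1$ at $v_1$. Then $\tilde\gamma_2:=\tilde\gamma^{-1}\tilde\gamma_1$ has the same norm and type as $\tilde\gamma_1$. It therefore has the same content, and it lies in $\cO$. The elements
\[
x_\pm:=\tilde\gamma_1\pm\tilde\gamma_2\in\cO
\]
are nonzero, and they are orthogonal with respect to the norm form.

After conjugating by $y$, write $B_{v_1}=\CC\oplus\CC\mathbf{j}$, where $\CC^\times$ maps onto $K$. Then
\[
\tilde\gamma^{-1}=1+O(T^{-1})+O(T^{-1/2})\mathbf{j},\qquad\tilde\gamma_1=O(T)+O(T^{1/2})\mathbf{j},
\]
and hence
\[
x_+=O(T)+O(T^{1/2})\mathbf{j},\qquad x_-=O(1)+O(T^{1/2})\mathbf{j}.
\]
At each compact place $\tilde\gamma=\pm1+O(1/T)$. So one of $x_\pm$ is $O(1)$ there, and the other is $O(T)$. We fix these signs, and we let $i$ be the number of minus signs.

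We multiply $x_+$ and $x_-$ by units depending only on $T$ and the signs, so that both become $O(1)$ at all compact places. At $v_1$, each then lies in a box with two sides $O(r_\pm T^{1/2})$ and two sides $O(r_\pm)$, where
\[
r_-=T^i,\qquad r_+=T^{g-1/2-i}.
\]
Let $x$ be the element with the smaller parameter $r$, and let $x'$ be the other one, with parameter $r'$. The two exponents differ by at least $1/2$. Thus
\[
r\geq1,\qquad rT^{1/2}\leq r',\qquad rr'=T^{g-1/2}.
\]

Suppose that the line $Fx$ has height $\asymp H$, where $1\ll H\ll rT^{1/2}$. It has a generator $x_0\in\cO$ of bounded content, of size $\asymp H$ at $v_1$ and $\asymp1$ at the other places. Write $x=\xi x_0$. Then $\xi$ lies in a fixed fractional ideal and is $O(1)$ at the compact places. At $v_1$ we therefore have $1\ll|\xi|\ll rT^{1/2}/H$. It follows that $x_0$ lies in a bounded dilate of the box for $x$. So there are $O(H^2r^2)$ choices for $x_0$, and $O(rT^{1/2}/H)$ choices for $\xi$.

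The element $x'$ lies in the lattice $\cO\cap x_0^\perp$, which has covolume $\asymp H$. The obvious solutions of the linear equation defining $x_0^\perp$ give three $F$-independent lattice vectors of size $O(H)$ at $v_1$ and $O(1)$ elsewhere. Since $H\ll r'$, a bounded dilate of the box for $x'$ contains $3g$ lattice vectors that are independent over $\RR$. The number of lattice points in the box is therefore bounded by a constant times volume over covolume. This gives $O(r'^3T/H)$ choices for $x'$.

Each dyadic range for $H$ thus contributes
\[
\ll H^2r^2\cdot\frac{rT^{1/2}}H\cdot\frac{r'^3T}H=(rr')^3T^{3/2}=T^{3g}.
\]
This proves \eqref{pairgoal}.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm1} and~\ref{thm2}}
For Theorem~\ref{thm1}, take $Q=T$ and $L=T^\vartheta$. Lemmata~\ref{lem:classical} and~\ref{lem:quat} give $\cE\ll h(1)L^{-1+\eps}$. By \eqref{all},
\[
\sum_{\Phi\in\cF(T)}\dim\tau_\Phi\cdot\cD(\Phi)^2\ll h(1)T^{2d-\vartheta+\eps}.
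\]
Dividing by the lower bounds of Lemma~\ref{lem:size} gives both mean square estimates. The last assertion follows from Chebyshev's inequality.

For Theorem~\ref{thm2}, take $Q\asymp T^{1/2}$ and $L=T^g$. Here $\dim\tau_\Phi\asymp T^{g-1}$ and $h(1)\asymp T^{3g-1}$. By \eqref{bad} and Lemma~\ref{lem:quat}, there are $O(T^{g+1+\eps})$ bad forms. This is $O(T^{2g-\eta})$, because $g\geq2$ and $\eta<1$. By \eqref{good} and Lemmata~\ref{lem:quat} and~\ref{lem:pairs},
\[
\sum_{\Phi\in\cH(T)\text{ good}}\cD(\Phi)^2\ll T^{2g+\eps}\bigl(T^2\cdot T^{-g}+T\cdot T^{1-g}+T^2\cdot T^{-g}\bigr)\ll T^{g+2+\eps}.
\]
Hence at most $O(T^{2g-2\eta+\eps})$ good forms have $\cD(\Phi)>T^{1-g/2+\eta}$. \qed

\subsection{Proof of Theorem~\ref{thm3}}
Let $\ell$ be the absolute rank of $\bG$. Every $\gamma\in\bG(F)$ is semisimple, so
\[
D(\gamma):=\det(1-\Ad\gamma\mid\mathfrak{g}/\mathfrak{g}_\gamma)\in F^\times,
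\]
where $\mathfrak{g}=\operatorname{Lie}(\bG)$ and $\mathfrak{g}_\gamma$ is the fixed space of $\Ad\gamma$.

Let $\gamma$ be non-central, and let $U\neq0$ be the span of the roots $\alpha$ with $\alpha(\gamma)\neq1$. The reflections in the remaining roots permute these roots. Hence every root lies in $U$ or in $U^\perp$, and $\dim U=\ell$ by irreducibility. So at least $\ell$ positive roots satisfy $\alpha(\gamma)\neq1$.

Weyl's character formula at singular elements bounds $|\tr\rho_v(\gamma)|/\dim\rho_v$ by a constant times $|D(\gamma)|_v^{-1/2}m(\rho_v)^{-n(\gamma)}$, where $n(\gamma)$ is the number of these positive roots; see \cite[Lem.~6.10]{ST}. Thus
\[
|h(\gamma^y)|\ll h(1)\,m(\rho)^{-\ell}\prod_{v\text{ compact}}|D(\gamma)|_v^{-1/2},
\]
where the product runs over the compact archimedean places.

Fix $p,p'\in\cP$, and let $\gamma$ contribute to \eqref{defE}. Then $D(\gamma)$ is bounded at the non-compact archimedean places and at $S$. It is integral at all other finite places except possibly $p$ and $p'$. If $\gamma$ has Cartan parameter $\nu$ at $p$, then $|D(\gamma)|_p\leq q_p^{2\langle\varrho,\nu\rangle}$, because $D(\gamma)$ is an integral combination of the traces of the maps $\bigwedge^i\Ad\gamma$. The same holds at $p'$. The product formula and \eqref{heckebound} now give
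\[
|h(\gamma^y)|\,(t_p^{*2}*t_{p'}^{*2})(\gamma^y)\ll h(1)\,m(\rho)^{-\ell}.
\]
The support of $t_p^{*2}*t_{p'}^{*2}$ consists of $O(L^{8\langle\varrho,\mu\rangle})$ cosets of $K_f$. Each coset accounts for $O(1)$ elements $\gamma$, since $h$ has bounded support. Therefore
\[
\cE\ll h(1)L^{8(h^\vee-1)}m(\rho)^{-\ell}.
\]

Every irreducible root system satisfies $(8h^\vee-7)/\ell\leq233/8$, with equality for $E_8$. We take $L$ to be a large constant times $m(\rho)^{8/233}$, so that $\cE\ll h(1)/L$. Since $8/233>1/30$, the theorem follows from \eqref{all} with $Q=T$ and from Lemma~\ref{lem:size}. \qed

\subsection{Proof of Corollary~\ref{cor}}
By Theorem~\ref{thm1}, the eigenforms with $\cD(\Phi)\leq1$ and $t:=t_\Phi\geq2$ account for a proportion of the spectrum that tends to one. In each of them we choose an orthonormal basis at random, as VanderKam \cite{VdK} did on the sphere.

Let $m=\dim\tau_\Phi$. Evaluation at $y\in Y$ is a linear form on $\Phi$ of norm $\sqrt m\,|\Phi(y)|$. For a uniformly random unit vector $\phi\in\Phi$ and $s\geq1$, it follows that
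\[
\mathbb{P}\bigl(|\phi(y)|^2>s|\Phi(y)|^2\bigr)\leq e^{-s/2}.
\]
By the Sobolev inequality, all unit vectors in $\Phi$ have Lipschitz constant $t^{O(1)}$. So it suffices to control them on a net of $t^{O(1)}$ points. Also $m\leq t^{O(1)}$. We take $s$ to be a large multiple of $\log t$, and we apply a union bound over the net and the basis. As $|\Phi|\ll1$, with positive probability every basis vector satisfies $\|\phi\|_\infty\ll\sqrt{\log t}$. In the remaining eigenforms we choose arbitrary orthonormal bases. \qed

\end{document}
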